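\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[linesnumbered,ruled,noend]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\eps}{\epsilon}
\newcommand{\cnt}{\mathsf{cnt}}
\newcommand{\pend}{\mathsf{pend}}
\newcommand{\pal}{\mathcal{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title{Streaming Edge Coloring Near Vizing's Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Vizing's theorem, the edges of a simple graph with $n$ vertices and maximum degree $\Delta$ can be properly colored with $\Delta+1$ colors. We ask how close to this bound one can get in the W-streaming model, where an algorithm reads the edges once, in adversarial order, and writes their colors to an output stream.

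Earlier algorithms use $\tilde O(\Delta^{4/3+\eps})$ colors in $\tilde O(n)$ space [Chechik, Chen, and Zhang, 2025], or $O(\Delta)$ colors in $\tilde O(n\sqrt\Delta)$ space with randomization [Ghosh and Stoeckl, 2024] [Saneian and Behnezhad, 2024]. Even the greedy bound $2\Delta-1$ was not known to be attainable in sublinear space.

We give a deterministic polynomial-time algorithm that uses $(1+\eps)\Delta$ colors and $n\cdot 2^{O(\sqrt{\log\Delta\cdot\log(\eps^{-1}\log n)})}$ space. In particular, $\Delta+o(\Delta)$ colors are attainable in $n^{1+o(1)}$ space. We also prove that $(1+\eps)\Delta$ colors require $\Omega(n/\eps)$ bits, even with randomization and on bipartite graphs. Thus $\Delta+1$ colors require $\Omega(n\Delta)$ bits. For polynomially large $\Delta$, almost-linear space suffices exactly when $\Delta^{1-o(1)}$ extra colors are allowed.
\end{abstract}

\section{Introduction}

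Consider a simple graph $G=(V,E)$ with $n$ vertices and maximum degree $\Delta$. A proper edge coloring of $G$ partitions $E$ into matchings, one for each color. At least $\Delta$ colors are needed, the greedy algorithm uses at most $2\Delta-1$, and Vizing~\cite{Viz64} proved that $\Delta+1$ are enough. In a restricted model of computation, the central question is usually whether one can beat the greedy bound and approach Vizing's. In the online model, for instance, this was conjectured for $\Delta=\omega(\log n)$ in~\cite{BMN92} and proved three decades later~\cite{BSVW24,BSVW25}.

We study this question when the restricted resource is memory. In the W-streaming model~\cite{DFR09}, the algorithm makes one pass over the edges and writes colored edges to a stream that it cannot read back. It must therefore avoid conflicts with colors that it has printed and has no room to remember.

The study of this problem began with~\cite{BDH19}, which obtained $O(\Delta^2)$ colors in $\tilde O(n)$ space\footnote{$\tilde O(\cdot)$ suppresses factors polylogarithmic in $n$.} and asked whether $O(\Delta)$ colors are possible with near-linear memory. A trade-off of $O(\Delta^2/s)$ colors in $\tilde O(ns)$ space followed~\cite{CL21,ASZ22}. For $\tilde O(n)$ space, the number of colors was then reduced to $\tilde O(\Delta^{1.5})$~\cite{SB24,CMZ24}, and to $\tilde O(\Delta^{4/3+\eps})$ by the deterministic algorithm of Chechik, Chen, and Zhang~\cite{CCZ25}. For $O(\Delta)$ colors, the randomized algorithms of~\cite{GS24,SB24} use $\tilde O(n\sqrt\Delta)$ space. A bound of $(1+o(1))\Delta$ colors is known when the edges arrive in random order~\cite{CL21}. For adversarial order and general $\Delta$, we know of no earlier sublinear-space algorithm that matches even the greedy bound. The closest lower bound is $\Omega(n)$ bits for deterministic online algorithms that beat greedy~\cite{GS24}. It does not exclude a $(\Delta+1)$-edge coloring in $\tilde O(n)$ space.

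\subsection{Our Results}

Our main result is that Vizing's bound can be reached asymptotically, in almost-linear space and without randomness. Throughout, the algorithm is given $n$ and $\Delta$ in advance.

\begin{theorem}\label{upper}
For every $1/\Delta\le\eps\le1$, there is a deterministic polynomial-time W-streaming algorithm that properly edge colors any simple $n$-vertex graph of maximum degree at most $\Delta$ with at most $(1+\eps)\Delta$ colors, using
\[
n\cdot 2^{O\left(\sqrt{\log\Delta\,\cdot\,\log(\eps^{-1}\log n)}\right)}
\]
words of space.
\end{theorem}

For every $\delta>0$ the space is at most $n\Delta^{\delta}(\eps^{-1}\log n)^{O(1/\delta)}$, and it is $n^{1+o(1)}$ whenever $\eps\ge n^{-o(1)}$. Our second result shows that the space must grow as $\eps$ shrinks.

\begin{theorem}\label{lower}
There is a constant $\eps_0>0$ such that the following holds for all sufficiently large $n$, all $\log^2n\le\Delta\le n/\log^2n$, and all $1/\Delta\le\eps\le\eps_0$. Suppose a randomized W-streaming algorithm outputs a proper $(1+\eps)\Delta$-edge coloring with probability at least $0.99$ on every simple bipartite $n$-vertex input of maximum degree at most $\Delta$. Then it uses $\Omega(n/\eps)$ bits of space.
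\end{theorem}

In particular, $\Delta+O(1)$ colors require $\Omega(n\Delta)$ bits, so storing the whole graph is optimal for Vizing's theorem up to a factor $O(\log n)$. The two theorems leave a gap in the exact dependence on $\eps$, but they determine when almost-linear space is enough.

\begin{corollary}
Let $\log^{\omega(1)}n\le\Delta\le n/\log^2n$ and $1\le x\le\Delta$. A $(\Delta+x)$-edge coloring can be computed in $n\Delta^{o(1)}$ space if and only if $x=\Delta^{1-o(1)}$. This holds for both deterministic and randomized algorithms.
\end{corollary}

Only the base case of our recursion delays its output. Replacing the base case gives online algorithms, which color each edge as it arrives. The online algorithm of~\cite{GS24} needs randomization and $\tilde O(n\sqrt\Delta)$ space for $O(\Delta)$ colors.

\begin{corollary}\label{online}
There is a deterministic polynomial-time online algorithm with $(2+o(1))\Delta$ colors and $n\cdot2^{O(\sqrt{\log\Delta\log\log n})}$ space. If $\Delta=\omega(\log n)$, there is a deterministic online algorithm with $(1+o(1))\Delta$ colors whose memory between arrivals obeys the same bound.
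\end{corollary}

In the second statement we do not bound the computation performed while a single edge is processed.

\subsection{Technical Overview}

\paragraph*{Previous Approaches.}
Our algorithm builds on three ideas from earlier work.
\begin{itemize}
\item A vertex can run through a range of colors using only a private shift and a counter~\cite{SB24,GS24}. Random shifts can be replaced by expanders~\cite{CCZ25}.
\item The stream can be cut into phases in which all vertices agree on a few palettes. Vertices of high degree in a phase are rare, so they can afford more memory~\cite{CMZ24,CCZ25}.
\item If two endpoints each hold a large enough pseudorandom set of unused colors, then the two sets intersect~\cite{GS24}.
\end{itemize}
These algorithms leave at least a constant fraction of their colors unused. They do so when they reduce to bipartite graphs, when they give different degree classes separate colors, and when they retry failed edges with fresh colors. We can afford none of these losses.

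\paragraph*{Splitting the Degree.}
We divide the colors into palettes and assign a palette to each edge, so that every vertex has nearly the same number of edges in all palettes. Splitting a graph in this way and applying Vizing's theorem to the parts is classical~\cite{KS87}, but by itself it saves no memory. We add two requirements: a vertex uses each palette during only one phase, and in each phase an average vertex uses only $\Lambda^{O(1)}$ palettes, where $\Lambda\approx\eps^{-1}\log^2n$.

A phase is then a new coloring instance whose vertices are pairs (vertex, palette), and it can be forgotten when it ends. Using $k^{O(1)}$ words per vertex, we divide the degree by $k$ and multiply the number of vertices by only $\Lambda^{O(1)}$. The recursion thus takes space $nk^{O(1)}\Lambda^{O(\log_k\Delta)}$, and optimizing $k$ gives Theorem~\ref{upper}.

\paragraph*{Filling the Palettes.}
A vertex opens palettes in groups that we call \emph{tiles}, and an edge takes a palette common to the tiles of its endpoints. In each phase there is a public set of palettes, made of \emph{windows}, for each of $O(\log k)$ sizes. The busier endpoint of an edge determines the size and opens a dense subset of that set. The other endpoint opens a sparse subset. A vertex opens a large tile only after receiving many edges in the phase, so unfinished tiles waste little.

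Two kinds of balance are needed. Over the whole stream, the tiles of a vertex must pack almost perfectly into the set of palettes; we choose the windows adaptively to ensure this. Inside a tile, the edges must spread evenly over the palettes. Since the graph is simple, these edges lead to distinct neighbors. An extractor guarantees that almost every neighbor meets the tile in a representative sample, and the few exceptions are too few to overload a palette. Both arguments use exponential potentials, as in online load balancing~\cite{AAF97}.

\paragraph*{The Lower Bound.}
At any moment, the adversary may attach new vertices of degree $\Delta$, each of which needs almost every color. So the algorithm must keep all color classes nearly equal in size at all times. On the other hand, we show that an algorithm with $s$ bits per vertex, run on a random graph, prints much of a typical color class in $O(s)$ short bursts. These facts are compatible only if $s=\Omega(\min\{1/\eps,\sqrt\Delta\})$.

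For $\eps\ll1/\sqrt\Delta$ we attach a gadget that forces two random sets of $t$ vertices to have used each color almost equally often. The two counts actually differ by about $\sqrt t$, and only edges that have not been printed yet can make up the difference. This is similar in spirit to the $\Delta+\Omega(\sqrt\Delta)$ lower bound for online algorithms~\cite{CPW19}, which cannot hold edges back.

\section{Preliminaries}

\paragraph*{Basic Terminologies.}
We write $[k]=\{1,\dots,k\}$ and identify $\ZZ_k$ with $\{0,\dots,k-1\}$. The base of $\log$ is $2$. For a function $f$ on a finite set $X$, let $f(X)=\sum_{x\in X}f(x)$ and $\avg_Xf=f(X)/|X|$. A word has $O(\log n)$ bits. Besides the usual Chernoff and Hoeffding bounds, we use the following form for a sum $X$ of independent indicators:
\begin{equation}\label{chernoff}
\Pr[X\ge x]\le2^{-x}\qquad\text{for all }x\ge6\,\mathbb E[X].
\end{equation}

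\paragraph*{Problem Definition.}
The algorithm knows the vertex set $[n]$ and an upper bound $\Delta<n$ on the degrees, and it reads each edge once. At any time, including after the stream ends, it may print edges that it has read. An edge is printed as its two endpoints together with a color. The output is a proper $C$-edge coloring if every edge is printed exactly once, all colors lie in $[\lfloor C\rfloor]$, and adjacent edges have different colors. In the lower bound, an algorithm with $S$ bits of space is an arbitrary machine with at most $2^S$ states and free access to a random string.

\paragraph*{Extractors.}
A map $\mathsf{Ext}:\{0,1\}^\nu\times\{0,1\}^d\to\{0,1\}^r$ is a \emph{strong $(\kappa,\xi)$-extractor} if, for every $x$ of min-entropy at least $\kappa$ and an independent uniform seed $z$, the pair $(z,\mathsf{Ext}(x,z))$ is $\xi$-close to uniform in total variation distance.

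\begin{lemma}[\cite{GUV09}]\label{guv}
There is a constant $C$ such that for $0<\xi<1/2$ and $C\log(\nu/\xi)\le\kappa\le\nu$, there is a polynomial-time computable strong $(\kappa,\xi)$-extractor with $d=O(\log(\nu/\xi))$ and $r\ge\kappa/2$.
\end{lemma}

We use it as a sampler, following~\cite{Zuc97}.

\begin{lemma}\label{sampler}
Let $Q,k\le N$ be powers of two and let $1/N\le\xi<1/2$. There are a set $Z$ of size $(Q\xi^{-1}\log N)^{O(1)}$ and maps $\alpha_v:Z\to\ZZ_Q$ and $\beta_v:Z\to\ZZ_k$ for $v\in[N]$, computable in time $\log^{O(1)}N$, with the following properties.
\begin{enumerate}[(1)]
\item Every $\alpha_v$ takes each value exactly $|Z|/Q$ times.
\item For every test $F:Z\times\ZZ_Q\times\ZZ_k\to[0,1]$, all but $(Qk\xi^{-1}\log N)^{O(1)}$ elements $v\in[N]$ \emph{pass} the test, meaning that
\[
\Big|\frac1{|Z|}\sum_{z\in Z}F(z,\alpha_v(z),\beta_v(z))-\avg F\Big|\le\xi .
\]
\end{enumerate}
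\end{lemma}
\begin{proof}
Apply Lemma~\ref{guv} with $\nu=O(\log N)$ and $\kappa=O(\log(Qk\xi^{-1}\log N))$. Truncate the output to $\log(Qk)$ bits and read it as a pair $(\alpha_v(z),\beta_v(z))$. If $2^\kappa$ elements $v$ failed a test in the same direction, the uniform distribution on them would contradict the extractor property. This gives (2).

To obtain (1), append $a\in\ZZ_Q$ to the seed and add $a$ to the first output. Property (2) is preserved: apply it to the test $(z,\alpha,\beta)\mapsto\frac1Q\sum_aF((z,a),\alpha+a,\beta)$.
\end{proof}

\section{Deterministic \texorpdfstring{$(1+\eps)\Delta$}{(1+eps)Delta} Edge Coloring}

In this section we prove Theorem~\ref{upper}. The algorithm applies the following splitting step recursively.

\begin{lemma}\label{split}
There is an integer constant $c_0$ such that the following holds. Let $N,D$ be integers and let $\Lambda,k\ge2$ be powers of two with $\log^2N\le\Lambda\le k$ and $k^{c_0}\le D\le N$. From these parameters one can compute a set $\pal$, whose elements are called palettes, and an integer $D'$ with
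\[
\Lambda^{20}\le D'\le D/k,\qquad|\pal|\cdot D'\le(1+O(1/\Lambda))D.
\]
Moreover, there is a deterministic polynomial-time algorithm with space $Nk^{O(1)}$ that reads a simple graph on $[N]$ of maximum degree at most $D$ and cuts the stream into phases of consecutive edges. On the arrival of each edge, it either assigns the edge a palette or rejects it, so that:
\begin{enumerate}[(1)]
\item Each vertex has at most $\min\{k^{O(1)},D/\Lambda\}$ rejected edges.
\item For each vertex $v$ and palette $p$, at most $D'$ edges at $v$ receive $p$, and they all lie in one phase.
\item In each phase, there are at most $\Lambda^{c_0}N$ pairs $(v,p)$ such that an edge at $v$ receives $p$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{upper}]
Assume $\Delta\ge2$. Let $\Lambda$ be the least power of two above $C\eps^{-1}\log^2n$, for a large constant $C$, and let $k=2^{\lceil\sqrt{\log\Delta\log\Lambda}\rceil}$. We define a procedure $\textsc{Color}(N,D)$ and run $\textsc{Color}(n,\Delta)$.

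If $D<k^{c_0}$, the procedure stores its input. At the end it prints a $(D+1)$-edge coloring, which takes polynomial time and $O(ND)$ space~\cite{MG92}.

Otherwise it runs the algorithm of Lemma~\ref{split}. Rejected edges are stored and colored greedily with at most $2D/\Lambda$ separate colors. For each phase, the procedure starts a new copy of $\textsc{Color}(\Lambda^{c_0}N,D')$. An edge $(u,v)$ with palette $p$ is sent to this copy as an edge between $(u,p)$ and $(v,p)$, where pairs are numbered in order of first appearance in the phase. By (2) and (3), this is a valid simple input. When the copy gives the edge color $x$, the procedure gives it color $(p,x)$. At the end of the phase, the copy finishes and its memory is released.

If $\Delta<\Lambda$, then $\Delta\le k$ and there is no recursion. Otherwise $k\ge\Lambda$, and the depth $h$ of the recursion is at most $\log_k\Delta$, so $\Lambda^h\le\min\{k,\Delta\}$. Every call therefore has $N\le n^{c_0+1}$, so $\log^2N\le\Lambda$ and Lemma~\ref{split} applies. Every call also has $N\le nk^{c_0}$. Only one call is active at each depth, so the total space is $nk^{O(1)}$.

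By (2), two adjacent edges with the same palette are adjacent in the same recursive call. Hence the coloring is proper, by induction. If a call with degree bound $D$ uses $\chi$ colors and its recursive calls use $\chi'\ge D'$ colors, then $\chi\le|\pal|\chi'+2D/\Lambda$. This gives $\chi/D\le(1+O(1/\Lambda))\chi'/D'$. For $h\ge1$ the base case has degree bound at least $\Lambda$, so the total number of colors is at most $(1+O(1/\Lambda))^{h+1}\Delta\le(1+\eps)\Delta$. For $h=0$ it is $\Delta+1\le(1+\eps)\Delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{online}]
Run the same recursion with $\eps=1/\log n$. Coloring the base case greedily gives the first statement. For the second, use \cite[Theorem~3.1]{BSVW25}: there is a deterministic online algorithm that colors $N$-vertex graphs of known maximum degree $D$ with $D+O(D^{15/16}\log^{1/16}N)$ colors. The base case stores its edges in order and reruns this algorithm at each arrival. In the base case, either $D\ge\Lambda^{20}$ or $(N,D)=(n,\Delta)$. In both situations $D=\omega(\log N)$, so it uses $(1+o(1))D$ colors.
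\end{proof}

\subsection{Proof of Lemma~\ref{split}}

The constants hidden in this subsection do not depend on $c_0$, which is chosen last. Since $\log N\ge c_0$, we have $\Lambda\ge c_0\log N$. So we may assume that $\Lambda$ exceeds any fixed constant, and that it exceeds the logarithm of any quantity of size $N^{O(1)}$.

\subsubsection{Data Structures}

\paragraph*{Parameters.}
Let $m=\log k$ and $Q=\Lambda^5$. Take $Z,\alpha_v,\beta_v$ from Lemma~\ref{sampler} with $\xi=\Lambda^{-12}$. Then $|Z|=\Lambda^{O(1)}$, and each test is failed by at most $k^{O(1)}$ vertices. Define
\[
\pal=[Q]\times Z\times\ZZ_k,\qquad
b=\left\lceil\Big(1+\frac{11}\Lambda\Big)\frac D{kQ}\right\rceil,\qquad
B=\frac b{|Z|}.
\]
The value $B$ is the intended number of edges with a given palette at a vertex. Note that $B\ge k^{c_0-O(1)}$ and $|\pal|B=Qkb\le(1+12/\Lambda)D$.

\paragraph*{Phases, Types, and Tiles.}
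Each phase consists of $\Lambda^2bN$ edges, except that the last may be shorter. When an edge $e$ arrives, count at each endpoint the edges of the current phase, including $e$. The endpoint with the larger count $d$ is \emph{heavy} for $e$ and the other is \emph{light}; ties are broken by name. The \emph{scale} of $e$ is the least $\sigma\in\{0,\dots,m-1\}$ with $d\le2^\sigma\Lambda b$, or $m$ if there is no such $\sigma$.

The \emph{type} of $e$ at an endpoint is $(\sigma,\text{heavy})$ or $(\sigma,\text{light})$, according to the role of that endpoint. The first type has \emph{weight} $2^\sigma$ and the second has weight $1$.

Each vertex keeps at most one open \emph{tile} of each type, and a tile has the weight of its type. At each endpoint, $e$ is \emph{charged} to the open tile of its type; one is opened if necessary. A tile of weight $w$ closes after $wb$ edges have been charged to it, or when the phase ends.

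\paragraph*{Counters and Windows.}
Partition $\ZZ_k$ into $k/2^\sigma$ intervals of length $2^\sigma$, called \emph{$\sigma$-blocks}. For each vertex $v$, type $\tau$ of scale $\sigma$, index $i\in[Q]$, and $\sigma$-block $W$, we keep a counter $\cnt_{v,\tau}(i,W)$. It starts at zero and is never reset. With $\lambda_\sigma=1/(2^\sigma\Lambda^2)$, define
\[
\Psi_{v,\tau}=\avg_{(i,W)}(1+\lambda_\sigma)^{\cnt_{v,\tau}(i,W)},\qquad
\omega_{v,\tau}(i,W)=\frac{(1+\lambda_\sigma)^{\cnt_{v,\tau}(i,W)}}{\Psi_{v,\tau}}.
\]
At the start of each phase, the algorithm will select a $\sigma$-block $W_\sigma(i)$, called a \emph{window}, for every $\sigma$ and $i$. The windows are shared by all vertices. It will also select a set $J_{v,\tau}\subseteq[Q]$ for every $v$ and $\tau$. These choices stay fixed during the phase.

\paragraph*{The Palettes of a Tile.}
Suppose $v$ opens a tile $T$ of type $\tau$, scale $\sigma$, and weight $w$. For each $i\in J_{v,\tau}$, write
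\[
\cnt_{v,\tau}(i,W_\sigma(i))=2^\sigma g_i+j_i\qquad\text{with }0\le j_i<2^\sigma,
\]
and then increase this counter by $w$. For a heavy type, $j_i$ is always $0$.

Over the whole stream, $v$ numbers the distinct pairs $(\tau,g_i)$ that it encounters by $0,1,2,\dots$, in order of first appearance. Let $a_i$ be the number of $(\tau,g_i)$. Lemma~\ref{pack} shows that $a_i<Q$.

We identify $T$ with the set of palettes $\bigcup_{i\in J_{v,\tau}}T_i$, where
\[
T_i=\begin{cases}
\{(i,z,y):\alpha_v(z)=a_i,\ y\in W_\sigma(i)\}&\text{if $\tau$ is heavy,}\\
\{(i,z,y):\alpha_v(z)=a_i,\ y\in W_\sigma(i),\ y\equiv\beta_v(z)+j_i\!\!\pmod{2^\sigma}\}&\text{if $\tau$ is light.}
\end{cases}
\]
In both cases $|T_i|=w|Z|/Q$.

\paragraph*{Loads.}
An open tile $T$ keeps a load $\ell_T(p)$ for each $p\in T$, initially zero. Let $n_T$ be the sum of these loads. With $\mu=\Lambda^2/B\le1/\Lambda$ and $\gamma=1+12/\Lambda$, define
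\[
\Psi_T=\avg_{p\in T}(1+\mu)^{\ell_T(p)},\qquad
\omega_T(p)=\frac{(1+\mu)^{\ell_T(p)}}{\Psi_T},\qquad
\Phi_T=\frac{\Psi_T}{(1+\gamma\mu/|T|)^{n_T}}.
\]

\subsubsection{Algorithm Description}

\paragraph*{Selecting Windows.}
At the start of a phase, for each scale $\sigma$, choose the windows so that every vertex $v$ and both types $\tau$ of scale $\sigma$ satisfy
\begin{equation}\label{window}
\frac1Q\sum_{i\in[Q]}\min\{\omega_{v,\tau}(i,W_\sigma(i)),\Lambda\}\le1+\frac1\Lambda .
\end{equation}
To see that this is possible, choose the windows independently and uniformly. Since $\omega_{v,\tau}$ has average $1$, the left side has expectation at most $1$. By Hoeffding's inequality, each of the $2N$ conditions fails with probability at most $\exp(-2Q/\Lambda^4)=e^{-2\Lambda}\le N^{-2}$. The method of conditional expectations~\cite{Rag88}, applied to the moment generating functions in this bound, finds valid windows deterministically in polynomial time and space $Nk^{O(1)}$.

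Now set $J_{v,\tau}=\{i:\omega_{v,\tau}(i,W_\sigma(i))<\Lambda\}$. By~\eqref{window},
\begin{equation}\label{bigJ}
|J_{v,\tau}|\ge(1-2/\Lambda)Q.
\end{equation}

\paragraph*{Assigning Palettes.}
Suppose an edge $e$ is charged to the tiles $T$ and $T'$. We call $e$ \emph{fair} to $T$ if $T\cap T'\ne\emptyset$ and
\[
\avg_{T\cap T'}\min\{\omega_T,\Lambda\}\le1+8/\Lambda .
\]
Fairness to $T'$ is defined symmetrically.

If $T\cap T'=\emptyset$, reject $e$. Otherwise assign $e$ a palette $p\in T\cap T'$, and increment the load of $p$ in each tile to which $e$ is fair. The palette $p$ is chosen to minimize the resulting value of $\Phi_T+\Phi_{T'}$. Algorithm~\ref{alg} summarizes one phase.

\begin{algorithm}[ht]
\caption{$\textsc{SplitPhase}$}\label{alg}
select windows satisfying~\eqref{window} and compute the sets $J_{v,\tau}$\;
\For{each edge $e$ of the phase}{
  compute the type of $e$ at both endpoints\;
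  charge $e$ to the open tiles $T,T'$ of these types, opening them if necessary\;
  \eIf{$T\cap T'=\emptyset$}{reject $e$\;}{
    assign $e$ the palette $p\in T\cap T'$ that minimizes the new value of $\Phi_T+\Phi_{T'}$\;
    increment the load of $p$ in each tile to which $e$ is fair\;
  }
  close each of $T,T'$ that has reached its limit on charged edges\;
}
close all tiles\;
\end{algorithm}

\subsubsection{Proof of Correctness}

We first show that unfinished tiles waste little.

\begin{lemma}\label{weight}
The tiles satisfy the following bounds.
\begin{enumerate}[(1)]
\item The tiles that one vertex opens over the whole stream have total weight at most $(1+5/\Lambda)D/b$.
\item The tiles that all vertices open in one phase have total weight at most $5\Lambda^2N$.
\item For a type of scale $\sigma<m$, the tiles of this type that one vertex opens in one phase have total weight at most $2^\sigma\Lambda$.
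\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $v$ has $d$ edges in a phase. Its full tiles have total weight at most $d/b$, and it has at most one other tile of each type. The light types and the heavy type of scale $0$ contribute at most $m+2\le\Lambda$ in this way. If $v$ uses a heavy type of scale $\sigma\ge1$, then $d>2^{\sigma-1}\Lambda b$, so these types contribute at most $4d/(\Lambda b)$ together. The total weight is therefore at most
\[
(1+4/\Lambda)d/b+\Lambda .
\]
There are at most $\lceil D/(2\Lambda^2b)\rceil\le D/(\Lambda^2b)$ phases, so summing over phases gives (1). The degrees in one phase sum to at most $2\Lambda^2bN$, so summing over vertices gives (2).

For (3), an edge of scale $\sigma<m$ is among the first $2^\sigma\Lambda b$ edges of the phase at both endpoints. The weight $w$ of the type divides $2^\sigma\Lambda$, so at most $2^\sigma\Lambda/w$ tiles are opened.
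\end{proof}

Next we show that the tiles of a vertex fit into $\pal$.

\begin{lemma}\label{pack}
Each vertex $v$ encounters at most $Q$ pairs $(\tau,g)$. All tiles that $v$ opens are pairwise disjoint.
\end{lemma}
\begin{proof}
Fix a type $\tau$ of scale $\sigma$, and let $w_\tau$ be the total weight of the tiles of this type that $v$ opens. We claim that every counter satisfies
\begin{equation}\label{counter}
\cnt_{v,\tau}(i,W)/2^\sigma\le(1+3/\Lambda)w_\tau/k+\Lambda^3 .
\end{equation}
If $\sigma=m$, there is only one block. By induction, all counters stay equal and $J_{v,\tau}=[Q]$. Each counter ends at $w_\tau$, and~\eqref{counter} holds.

Let $\sigma<m$ and $\lambda=\lambda_\sigma$. Consider a phase in which $v$ opens tiles of type $\tau$ with total weight $x$. Lemma~\ref{weight}(3) gives $\lambda x\le1/\Lambda$, so $(1+\lambda)^x-1\le(1+1/\Lambda)\lambda x$. The counters $(i,W_\sigma(i))$ with $i\in J_{v,\tau}$ increase by $x$, and the others do not change. By~\eqref{window}, the phase multiplies $\Psi_{v,\tau}$ by
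\[
1+\big((1+\lambda)^x-1\big)\frac{2^\sigma}{Qk}\sum_{i\in J_{v,\tau}}\omega_{v,\tau}(i,W_\sigma(i))
\le\exp\Big((1+1/\Lambda)^2\,\frac{\lambda2^\sigma x}k\Big),
\]
where $\omega_{v,\tau}$ is evaluated at the start of the phase. Initially $\Psi_{v,\tau}=1$, so every counter satisfies
\[
(1+\lambda)^{\cnt_{v,\tau}(i,W)}\le Qk\cdot\exp\big((1+1/\Lambda)^2\lambda2^\sigma w_\tau/k\big).
\]
Taking logarithms and using $\ln(1+\lambda)\ge\lambda/(1+\lambda)$ gives
\[
\cnt_{v,\tau}(i,W)/2^\sigma\le(1+\Lambda^{-2})\big((1+1/\Lambda)^2w_\tau/k+\Lambda^2\ln(Qk)\big),
\]
which implies~\eqref{counter}.

Now sum~\eqref{counter} over the $2(m+1)$ types and apply Lemma~\ref{weight}(1). The number of pairs $(\tau,g)$ is at most
\[
\Big(1+\frac3\Lambda\Big)\Big(1+\frac5\Lambda\Big)\frac D{bk}+2(m+1)(\Lambda^3+1)
\le\frac{1+9/\Lambda}{1+11/\Lambda}\,Q+\frac Q\Lambda\le Q .
\]

For disjointness, suppose a tile of $v$ contains $(i,z,y)$. The value $\alpha_v(z)=a_i$ determines its type $\tau$, its scale $\sigma$, and $g_i$. Its window $W$ at index $i$ is the $\sigma$-block containing $y$. The value $j_i$ is $0$ for a heavy type and $(y-\beta_v(z))\bmod2^\sigma$ for a light type. So the palette determines the value that the tile read from $\cnt_{v,\tau}(i,W)$. This counter increases whenever a tile reads it, so the tile is unique.
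\end{proof}

The next lemma says that almost every neighbor samples a tile accurately, whatever the state of that neighbor. Call two tiles \emph{compatible} if they have the same phase and scale, and one is heavy while the other is light. The two tiles of an edge are always compatible.

\begin{lemma}\label{meet}
For every tile $T$ and function $f:T\to[0,1]$, there is a set of at most $k^{O(1)}$ exceptional vertices with the following property. If $T'$ is compatible with $T$ and belongs to a vertex that is not exceptional, then $T\cap T'\neq\emptyset$ and
\[
\avg_{T\cap T'}f\le(1+5/\Lambda)\big(\avg_Tf+\Lambda^{-2}\big).
\]
\end{lemma}
\begin{proof}
Let $T$ have scale $\sigma$, weight $w$, and index set $J$. Extend $f$ by zero outside $T$. For $i\in J$, $a\in\ZZ_Q$, and $0\le j<2^\sigma$, define a test $F_{i,a,j}(z,\alpha,\beta)$. It is zero if $\alpha\ne a$, and otherwise it is given as follows.
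\begin{itemize}
\item If $T$ is heavy, it equals $f(i,z,y)$, where $y$ is the element of $W_\sigma(i)$ congruent to $\beta+j$ modulo $2^\sigma$.
\item If $T$ is light, it equals $\sum_yf(i,z,y)$. This sum has at most one nonzero term.
\end{itemize}
In both cases
\[
\avg F_{i,a,j}=\frac{f(T_i)}{Q|Z|w}=\frac{\avg_{T_i}f}{Q^2}.
\]
Define the same tests for the indicator function of $T$ in place of $f$. A vertex is exceptional if it fails any of these at most $2Q^2k$ tests.

Let $T'$ be a compatible tile of a vertex $v$ that is not exceptional, with index set $J'$. Fix $i\in J\cap J'$, and let $a,j$ be the values $a_i,j_i$ of $T'$. Since the two tiles use the same windows,
\[
\sum_zF_{i,a,j}(z,\alpha_v(z),\beta_v(z))=f(T_i\cap T'_i).
\]
As $Q^2\xi=\Lambda^{-2}$, the tests for $f$ and for the indicator function give
\[
f(T_i\cap T'_i)\le\frac{|Z|}{Q^2}\big(\avg_{T_i}f+\Lambda^{-2}\big),\qquad
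|T_i\cap T'_i|\ge\frac{|Z|}{Q^2}\big(1-\Lambda^{-2}\big).
\]
By~\eqref{bigJ}, $|J\cap J'|\ge(1-4/\Lambda)Q$, so $T\cap T'\ne\emptyset$. Since $f\ge0$ and all sets $T_i$ have the same size, summing over $i$ gives
\[
\avg_{T\cap T'}f\le\frac{|J|\,(\avg_Tf+\Lambda^{-2})}{|J\cap J'|\,(1-\Lambda^{-2})}
\le(1+5/\Lambda)\big(\avg_Tf+\Lambda^{-2}\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{unfair}
All but $k^{O(1)}$ of the edges charged to a tile $T$ are fair to $T$.
\end{lemma}
\begin{proof}
Divide these edges, in order of arrival, into runs of $\lceil1/(2\mu\Lambda)\rceil$ edges. At most $kb$ edges are charged to $T$, so the number of runs is at most $2\mu\Lambda kb+1=2k\Lambda^3|Z|+1=k^{O(1)}$.

Fix a run, and let $\omega^0$ be the function $\omega_T$ at its start. Since $\Psi_T$ never decreases, whenever an edge of the run arrives we have, pointwise,
\[
\omega_T\le(1+\mu)^{1/(2\mu\Lambda)}\omega^0\le(1+1/\Lambda)\omega^0.
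\]
Apply Lemma~\ref{meet} to $f=\min\{\omega^0,\Lambda\}/\Lambda$, for which $\avg_Tf\le1/\Lambda$. Consider an edge of the run whose other endpoint is not exceptional, and let $T'$ be its other tile. Then $T\cap T'\neq\emptyset$ and
\[
\avg_{T\cap T'}\min\{\omega_T,\Lambda\}\le(1+1/\Lambda)\cdot\Lambda\cdot(1+5/\Lambda)(\Lambda^{-1}+\Lambda^{-2})\le1+8/\Lambda,
\]
so the edge is fair to $T$. Since the graph is simple, each exceptional vertex accounts for at most one edge of the run.
\end{proof}

\begin{lemma}\label{load}
Every load $\ell_T(p)$ is at most $(1+O(1/\Lambda))B$.
\end{lemma}
\begin{proof}
We first show that assigning a palette to an edge $e$ does not increase $\Phi_T+\Phi_{T'}$. If $e$ is fair to $T$, remove from $T\cap T'$ all palettes with $\omega_T(p)\ge\Lambda$. Do the same for $T'$. By Markov's inequality, this removes at most a $2(1+8/\Lambda)/\Lambda\le3/\Lambda$ fraction of $T\cap T'$. Let $p$ be uniform among the remaining palettes. If $e$ is fair to $T$, then
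\[
\mathbb E[\omega_T(p)]\le\frac{1+8/\Lambda}{1-3/\Lambda}\le\gamma .
\]
Incrementing $\ell_T(p)$ multiplies $\Psi_T$ by $1+\mu\omega_T(p)/|T|$, so $\Phi_T$ does not increase in expectation. If $e$ is not fair to $T$, then $\Phi_T$ does not change. The same holds for $T'$, so the minimizing choice does not increase the sum.

A new tile has $\Phi_T=1$. By Lemma~\ref{weight}(2), the sum of $\Phi_T$ over all open and closed tiles of a phase therefore never exceeds $5\Lambda^2N$. It follows that
\[
(1+\mu)^{\ell_T(p)}\le|T|\Psi_T\le5\Lambda^2N|T|\cdot e^{\gamma\mu n_T/|T|}\le e^{\Lambda+\gamma\mu n_T/|T|}.
\]
If $T$ has weight $w$, then $n_T\le wb$, and $|T|\ge(1-2/\Lambda)w|Z|$ by~\eqref{bigJ}. Hence
\[
\ell_T(p)\le(1+\mu)\Big(\frac\Lambda\mu+\frac{\gamma B}{1-2/\Lambda}\Big)=(1+O(1/\Lambda))B.\qedhere
\]
\end{proof}

We can now complete the proof of Lemma~\ref{split}. Choose $c_0$ large enough that the bound of Lemma~\ref{unfair} is at most $B/\Lambda$.
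\begin{itemize}
\item \textbf{Property (1).} A rejected edge is fair to neither of its tiles. By Lemma~\ref{weight}(1), a vertex opens at most $kQ$ tiles. So it has $k^{O(1)}$ rejected edges, which is at most $D/\Lambda$ for large $c_0$.

\item \textbf{Property (2).} By Lemma~\ref{pack}, all edges at $v$ with palette $p$ are charged to a single tile, so they lie in a single phase. By Lemmas~\ref{unfair} and~\ref{load}, their number is at most $D':=\lfloor(1+C/\Lambda)B\rfloor$ for a suitable constant $C$. The required bounds on $D'$ and $|\pal|D'$ follow from the definition of $B$.

\item \textbf{Property (3).} A tile of weight $w$ has at most $w|Z|$ palettes. By Lemma~\ref{weight}(2), a phase uses at most $5\Lambda^2|Z|N\le\Lambda^{c_0}N$ pairs $(v,p)$.

\item \textbf{Space and time.} For each type, a vertex stores at most $Qk$ counters and one open tile with its loads. It also stores at most $Q$ pairs $(\tau,g)$. This is $k^{O(1)}$ words per vertex. The quantities $\Psi,\omega,\Phi$ are rational numbers of at most $Nk^{O(1)}$ words each. They are recomputed from the counters and loads when needed, in polynomial time.
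\end{itemize}

\section{Space Lower Bound}

In this section we prove Theorem~\ref{lower}; the notation is independent of the previous section. Fix an algorithm as in the theorem. By rounding $\eps$ down, assume that $\eps\Delta$ is a positive integer. Also assume $\eps\le10^{-3}$. Let $C=(1+\eps)\Delta$ and $N=\lfloor n/4\rfloor$. Suppose the algorithm uses at most $S=sN$ bits, where $s\ge1$. The proof has two components.

\begin{lemma}\label{burst}
We have $s=\Omega(\min\{1/\eps,\sqrt\Delta\})$.
\end{lemma}

\begin{lemma}\label{gadget}
There is a constant $c_1>0$ such that if $\eps\le c_1/\sqrt\Delta$, then $s=\Omega(1/\eps)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{lower}]
Use Lemma~\ref{gadget} when $\eps\le c_1/\sqrt\Delta$, and Lemma~\ref{burst} otherwise. In both cases $s=\Omega(1/\eps)$. For small enough $\eps_0$ this excludes $s=1$, so it also excludes algorithms with fewer than $N$ bits.
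\end{proof}

\subsection{The Input Distribution}

Let $L,R$ be disjoint sets of $N$ vertices. Form a random graph $G$ by including each pair in $L\times R$ independently with probability $p=\Delta/(2N)$. Note that $p\log N=o(1)$. With probability $1-o(1)$, the graph is \emph{typical}: its degrees are at most $3\Delta/4$, and it has $(1/2+o(1))N\Delta$ edges. On streams that violate the degree bound, we let the algorithm behave arbitrarily within its space bound.

The edges arrive in $T\le\Delta$ batches, where $T$ is chosen later. Before sampling $G$, fix a labeling of $L\times R$ by $[T]$ with the following properties.
\begin{enumerate}[(a)]
\item Each label is used at most $1.5N^2/T$ times.
\item Every set $U\subseteq L\cup R$ contains at most $2|U|^2/T+3|U|\log N$ pairs of each label.
\end{enumerate}
A uniformly random labeling has both properties with probability $1-o(1)$. Indeed, (a) follows from a Chernoff bound, and by~\eqref{chernoff} property (b) fails with probability at most $T\sum_{x\ge1}(2N)^xN^{-3x}$.

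Batch $j$ consists of the edges of $G$ with label $j$, in a fixed order. The batches are independent. With probability $1-e^{-\Omega(N)}$, each of them has at most $N\Delta/T$ edges.

\emph{Time $j$} refers to the end of batch $j$. Let $G_j$ be the graph read by time $j$, and let $e_j$ be its number of edges. Let $m_j(c)$ be the number of edges printed with color $c$ by time $j$. Call time $j$ \emph{good} if the output so far is a proper coloring of all but at most $S$ edges of $G_j$, and
\begin{equation}\label{uniform}
\sum_{c\in[C]}\Big|m_j(c)-\frac{e_j}\Delta\Big|\le5\eps\Delta N+S .
\end{equation}

\begin{lemma}\label{good}
Each time $j\in\{0,\dots,T\}$ is good with probability at least $0.98-o(1)$.
\end{lemma}
\begin{proof}
We consider two ways in which the stream might continue after time $j$. Both are valid inputs when $G$ is typical, and neither depends on the random string of the algorithm. So the algorithm is correct on both with probability at least $0.98-o(1)$.

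In the first continuation, the stream ends. A correct algorithm then prints all remaining edges of $G_j$. For a fixed random string, the set that it prints is determined by its state, so there are at most $2^S$ possibilities. The probability that one of these sets has more than $S$ pairs and is contained in $G$ is at most $2^Sp^S=o(1)$. This gives the first condition.

In the second continuation, we add $y=\lfloor N-e_j/\Delta\rfloor$ new vertices. List each $u\in L$ exactly $\Delta-\deg_{G_j}(u)$ times in a row, and deal the first $y\Delta$ entries cyclically to the new vertices as their neighbors. Since $y\ge N/4-1\ge\Delta$, the resulting graph is simple. It is bipartite, its maximum degree is $\Delta$, and every new vertex has degree exactly $\Delta$.

In a proper coloring of this graph, let $z_c$ be the number of new vertices that miss color $c$. Then $\sum_cz_c=y\eps\Delta\le\eps\Delta N$. Every edge has an endpoint in $L$, so $m_j(c)+y-z_c\le N$. Writing $x_c=m_j(c)-e_j/\Delta$, we get $x_c\le1+z_c$. Thus the positive values $x_c$ sum to at most $C+\eps\Delta N\le2\eps\Delta N$. By the first condition,
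\[
\sum_cx_c\ge e_j-S-(1+\eps)e_j\ge-S-\eps\Delta N.
\]
Therefore $\sum_c|x_c|=2\sum_c\max\{x_c,0\}-\sum_cx_c\le5\eps\Delta N+S$.
\end{proof}

\subsection{Proof of Lemma~\ref{burst}}

\paragraph*{Parameters.}
Let $h=\lceil4\cdot10^6s\rceil$ and $H=100h$. If $H>\Delta/(200s)$, then $s=\Omega(\sqrt\Delta)$ and we are done. Otherwise let $T$ be the largest multiple of $H$ that is at most $\Delta/(200s)$. Then $T\ge\Delta/(400s)$, so
\[
TS\le N\Delta/200,\qquad hT\ge10^4\Delta .
\]
Group the batches into $H$ \emph{epochs}, each of $T/H$ consecutive batches.

\paragraph*{Predicting When a Color Is Used.}
Let the \emph{transcript} $\pi$ consist of the random string and the states at times $1,\dots,T$. For a fixed random string, the event that the states take given values is an intersection of events, each concerning one batch. Hence the batches remain independent conditioned on $\pi$. Given $\pi$, the output during batch $j$ depends only on batch $j$.

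For $u\in L\cup R$ and $c\in[C]$, let $t(u,c)$ be the least $j\in[T]$ such that
\[
\Pr[\text{an edge at $u$ is printed with color $c$ by time $j$}\mid\pi]\ge1/10,
\]
and let $t(u,c)=\infty$ if there is no such $j$. Define $V_{j,c}=\{u:t(u,c)=j\}$. These sets depend only on $\pi$, and they are disjoint for each fixed $c$. Call $V_{j,c}$ \emph{small} if it has at most $2N/h$ vertices, and \emph{large} otherwise.

Call batch $j$ \emph{late} if, during this batch, the algorithm prints some color $c$ at a vertex $u$ with $t(u,c)<j$. Condition on $\pi$ and on such a batch. By independence, with probability at least $1/10$ the color $c$ was already printed at $u$, in which case the algorithm fails on $G$. So each batch is late with probability at most $0.1+o(1)$.

Call batch $j$ \emph{spoiled} if it is late, or if one of the following three times is not good: time $j$, the start of its epoch, and the end of its epoch. By Lemma~\ref{good}, each batch is spoiled with probability at most $0.16+o(1)$.

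\paragraph*{Counting the Edges.}
Put each edge of $G$ into the first of the following five classes that applies to it. We bound the expected size of each class. Events of probability $e^{-\Omega(N)}$ contribute $o(1)$, so we may assume that every batch has at most $N\Delta/T$ edges.

\begin{enumerate}[(1)]
\item \emph{Edges in spoiled batches.} Their expected number is at most $(0.16+o(1))N\Delta$.

\item \emph{Edges that are not printed during their own batch.} An unspoiled batch has at most $S$ of these, so there are at most $TS\le0.005N\Delta$.

\item \emph{Edges of a batch $j$ that are printed with a color $c$ such that $t(u,c)>j$ for an endpoint $u$.} Different edges of this class give different pairs $(u,c)$, because the output is proper at good times. For each pair $(u,c)$, the probability that $c$ is printed at $u$ in a batch before $t(u,c)$ is less than $1/10$. So the expected size of the class is at most $2NC/10\le0.22N\Delta$.
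\end{enumerate}
Every remaining edge lies in a batch $j$ that is not late. If its color is $c$, then both of its endpoints are in $V_{j,c}$.
\begin{enumerate}[(1),start=4]
\item \emph{Edges for which $V_{j,c}$ is small.} Let $Y_\pi$ be the set of pairs that, for some $j$ and $c$, have label $j$ and lie inside a small set $V_{j,c}$. By property (b) and $\sum_{j,c}|V_{j,c}|\le2NC$,
\[
p|Y_\pi|\le2NC\Big(\frac{2\Delta}{hT}+3p\log N\Big)\le\frac{N\Delta}{600}.
\]
By~\eqref{chernoff}, a fixed set of this size contains at least $N\Delta/100$ edges of $G$ with probability at most $2^{-N\Delta/100}$. For each random string there are at most $2^{TS}\le2^{N\Delta/200}$ transcripts. By a union bound, the class has at most $0.01N\Delta$ edges, except with probability $2^{-N\Delta/200}$.

\item \emph{Edges for which $V_{j,c}$ is large.} Each color has at most $h$ large sets, so this class involves at most $Ch$ pairs (color, epoch). Each epoch involved runs between two good times $j_0<j_1$. The number of edges printed with color $c$ in it is
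\[
m_{j_1}(c)-m_{j_0}(c)\le\frac NH+\Big|m_{j_1}(c)-\frac{e_{j_1}}\Delta\Big|+\Big|m_{j_0}(c)-\frac{e_{j_0}}\Delta\Big|.
\]
By~\eqref{uniform}, the size of the class is at most
\[
ChN/H+2H(5\eps\Delta N+S)\le0.011N\Delta+2H(5\eps\Delta N+S).
\]
\end{enumerate}

The expected number of edges of $G$ is $N\Delta/2$. Adding the five bounds gives
\[
N\Delta/2\le(0.406+o(1))N\Delta+2H(5\eps\Delta N+S).
\]
Since $H=O(s)$, we obtain $s(\eps+s/\Delta)=\Omega(1)$, which proves the lemma.

\subsection{Proof of Lemma~\ref{gadget}}

We may assume $s\le\Delta/200$, since otherwise $s\ge1/(200\eps)$. Present $G$ as a single batch. Let $\kappa>0$ be a small constant, let $K\ge32/\kappa$ be a large integer constant, and put
\[
t=(K\eps\Delta)^2,\qquad c_1=\kappa/(320K).
\]
Then $K^2\le t\le\Delta$. Choose distinct vertices $u_1,\dots,u_t\in L$ and, independently, distinct vertices $v_1,\dots,v_t\in R$, uniformly at random. Let $X_c$ be the number of vertices $u_i$ at which color $c$ has been printed by the end of the batch. Define $Y_c$ in the same way for the vertices $v_i$.

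\paragraph*{The Two Samples Differ.}
Suppose that $G$ is typical and time $1$ is good, and condition on $G$ and the output so far. The right side of~\eqref{uniform} is at most $N\Delta/100$, so at most $\Delta/20$ colors have $|m_1(c)-e_1/\Delta|>N/5$. In particular, at least $\Delta/2$ colors satisfy $N/4\le m_1(c)\le3N/4$.

For each such color, $X_c$ and $Y_c$ are independent hypergeometric variables with variance $\Theta(t)$, so each takes any given value with probability $O(1/\sqrt t)$. For small $\kappa$ and large $K$, we get $\Pr[|X_c-Y_c|\le\kappa\sqrt t]\le1/10$. By Markov's inequality, with probability at least $4/5$ at least half of these colors have $|X_c-Y_c|>\kappa\sqrt t$. In that case
\begin{equation}\label{differ}
\sum_c|X_c-Y_c|\ge\kappa\Delta\sqrt t/4 .
\end{equation}

\paragraph*{The Gadget.}
Take a complete bipartite graph on two sets $A,B$ of $\Delta$ new vertices each, and choose $t$ disjoint perfect matchings in it. From the $i$-th matching select
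\[
g_i=\Delta-\max\{\deg_G(u_i),\deg_G(v_i)\}
\]
edges. Replace each selected edge $(a,b)\in A\times B$ by the two edges $(u_i,a)$ and $(b,v_i)$. Append the resulting graph to the stream. When $G$ is typical, the whole input is simple and bipartite, with sides $L\cup B$ and $R\cup A$. Its maximum degree is $\Delta$, and all vertices in $A\cup B$ have degree exactly $\Delta$. It does not depend on the random string.

Suppose the algorithm colors this input properly. Let $X'_c$ count the edges of color $c$ between $L$ and $A$, and let $Y'_c$ count those between $R$ and $B$. The edges of color $c$ inside $A\cup B$ cover equally many vertices of $A$ and $B$. So $|X'_c-Y'_c|$ is at most the number of vertices in $A\cup B$ that miss $c$. Each of these $2\Delta$ vertices misses $\eps\Delta$ colors, and hence
\[
\sum_c|X'_c-Y'_c|\le2\eps\Delta^2 .
\]

Let $\pend(u)$ be the number of edges of $G$ at $u$ that were not printed by the end of the batch. For every $c$ we have $t-X_c-X'_c\ge0$, and
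\[
\sum_c(t-X_c-X'_c)=\sum_{i=1}^t\big(C-g_i-\deg_G(u_i)+\pend(u_i)\big).
\]
The same holds for $Y_c,Y'_c$ and the vertices $v_i$. By the triangle inequality,
\begin{equation}\label{agree}
\sum_c|X_c-Y_c|\le2\eps\Delta^2+2t\eps\Delta+\sum_i|\deg_G(u_i)-\deg_G(v_i)|+\sum_i\big(\pend(u_i)+\pend(v_i)\big).
\end{equation}

\paragraph*{Comparing the Bounds.}
Each degree in $G$ has mean $\Delta/2$ and variance at most $\Delta$. So the first sum on the right of~\eqref{agree} has expectation at most $2t\sqrt\Delta$. Conditioned on time $1$ being good, the second sum has expectation at most $2ts$. By Markov's inequality, each sum exceeds ten times its bound with probability at most $1/10$.

The failure probabilities of all the events we have used add up to at most $0.02+0.2+0.01+0.1+0.1+o(1)<1$. So there is an outcome in which all of them hold. For this outcome, \eqref{differ}, \eqref{agree}, and $t\le\Delta$ give
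\[
\kappa\Delta\sqrt t/4\le4\eps\Delta^2+20t(\sqrt\Delta+s).
\]
Since $4\eps\Delta^2=4\Delta\sqrt t/K\le\kappa\Delta\sqrt t/8$, it follows that
\[
s+\sqrt\Delta\ge\frac{\kappa\Delta}{160\sqrt t}=\frac{2c_1}\eps .
\]
By assumption $\sqrt\Delta\le c_1/\eps$, and therefore $s\ge c_1/\eps$. This proves the lemma.

\begin{thebibliography}{BSVW25}

\bibitem[AAF$^+$97]{AAF97}
James Aspnes, Yossi Azar, Amos Fiat, Serge Plotkin, and Orli Waarts.
On-line routing of virtual circuits with applications to load balancing and machine scheduling.
\emph{Journal of the ACM}, 44(3), 1997.

\bibitem[ASZ22]{ASZ22}
Mohammad Ansari, Mohammad Saneian, and Hamid Zarrabi-Zadeh.
Simple streaming algorithms for edge coloring. In \emph{ESA}, 2022.

\bibitem[BDH$^+$19]{BDH19}
Soheil Behnezhad, Mahsa Derakhshan, MohammadTaghi Hajiaghayi, Marina Knittel, and Hamed Saleh.
Streaming and massively parallel algorithms for edge coloring. In \emph{ESA}, 2019.

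\bibitem[BMN92]{BMN92}
Amotz Bar-Noy, Rajeev Motwani, and Joseph Naor.
The greedy algorithm is optimal for on-line edge coloring.
\emph{Information Processing Letters}, 44(5), 1992.

\bibitem[BSVW24]{BSVW24}
Joakim Blikstad, Ola Svensson, Radu Vintan, and David Wajc.
Online edge coloring is (nearly) as easy as offline. In \emph{STOC}, 2024.

\bibitem[BSVW25]{BSVW25}
Joakim Blikstad, Ola Svensson, Radu Vintan, and David Wajc.
Online edge coloring: Sharp thresholds. arXiv:2507.21560, 2025.

\bibitem[CCZ25]{CCZ25}
Shiri Chechik, Hongyi Chen, and Tianyi Zhang.
Improved streaming edge coloring. In \emph{ICALP}, 2025. arXiv:2504.16470.

\bibitem[CL21]{CL21}
Moses Charikar and Paul Liu.
Improved algorithms for edge colouring in the W-streaming model. In \emph{SOSA}, 2021.

\bibitem[CMZ24]{CMZ24}
Shiri Chechik, Doron Mukhtar, and Tianyi Zhang.
Streaming edge coloring with subquadratic palette size. In \emph{ICALP}, 2024.

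\bibitem[CPW19]{CPW19}
Ilan Reuven Cohen, Binghui Peng, and David Wajc.
Tight bounds for online edge coloring. In \emph{FOCS}, 2019.

\bibitem[DFR09]{DFR09}
Camil Demetrescu, Irene Finocchi, and Andrea Ribichini.
Trading off space for passes in graph streaming problems.
\emph{ACM Transactions on Algorithms}, 6(1), 2009.

\bibitem[GS24]{GS24}
Prantar Ghosh and Manuel Stoeckl.
Low-memory algorithms for online edge coloring. In \emph{ICALP}, 2024. Full version: arXiv:2304.12285.

\bibitem[GUV09]{GUV09}
Venkatesan Guruswami, Christopher Umans, and Salil Vadhan.
Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes.
\emph{Journal of the ACM}, 56(4), 2009.

\bibitem[KS87]{KS87}
Howard Karloff and David Shmoys.
Efficient parallel algorithms for edge coloring problems.
\emph{Journal of Algorithms}, 8(1), 1987.

\bibitem[MG92]{MG92}
Jayadev Misra and David Gries.
A constructive proof of Vizing's theorem.
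\emph{Information Processing Letters}, 41(3), 1992.

\bibitem[Rag88]{Rag88}
Prabhakar Raghavan.
Probabilistic construction of deterministic algorithms: Approximating packing integer programs.
\emph{Journal of Computer and System Sciences}, 37(2), 1988.

\bibitem[SB24]{SB24}
Mohammad Saneian and Soheil Behnezhad.
Streaming edge coloring with asymptotically optimal colors. In \emph{ICALP}, 2024.

\bibitem[Viz64]{Viz64}
Vadim G. Vizing.
On an estimate of the chromatic class of a $p$-graph.
\emph{Diskretnyi Analiz}, 3, 1964.

\bibitem[Zuc97]{Zuc97}
David Zuckerman.
Randomness-optimal oblivious sampling.
\emph{Random Structures \& Algorithms}, 11(4), 1997.

\end{thebibliography}

\end{document}
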